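# Minimum-weight non-zero perfect matchings and the nucleolus of matching games with capacity two

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic polynomial-time algorithm for the following problem. Given a graph with rational edge weights and edge labels in an abelian group, find a minimum-weight perfect matching whose label differs from a given value. It follows that the nucleolus of every weighted $b$-matching game with $b\le 2$ is computable in polynomial time. The case $b=3$ is known to be NP-hard. We also prove the conjecture, stated by Schlotter and Sebő, that a shortest odd cycle in a conservative undirected graph and a minimum-weight odd $T$-join can be found in polynomial time.

## 1. Introduction

In a *$b$-matching game*, the players are the vertices of an edge-weighted graph. The value $\nu(S)$ of a coalition $S$ is the maximum weight of a set of edges inside $S$ that has degree at most $b_v$ at each vertex $v$. These are the cooperative games behind network bargaining with capacities.

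Farczadi, Georgiou and Könemann [9] computed balanced bargaining outcomes for all capacities. They also showed that, already for $b=2$, these outcomes no longer correspond to the intersection of the core and the prekernel. The canonical point of that intersection is the *nucleolus*. It is the imputation $x$ that lexicographically maximizes the sorted vector of excesses $x(S)-\nu(S)$, and it is defined even when the core is empty.

### Previous results

**The nucleolus.**

- For $b=1$, Könemann, Pashkovich and Toth [13] gave a polynomial algorithm and asked about larger capacities.
- For $b=3$, Könemann, Toth and Zhou [14] proved NP-hardness, even on unweighted bipartite graphs. They also solved restricted cases with $b\le2$.
- Ebert and Ellerbrock [6] reduced the case $b\le 2$ to *Shortest Non-Zero Cycle*. Here an undirected graph has integer edge labels and *conservative* weights (no negative cycle), and one seeks a lightest cycle with non-zero label sum.
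- Aziz and Csáji [1] gave the same kind of reduction for the nucleon, the multiplicative analogue of the nucleolus. In October 2026 they recorded Shortest Non-Zero Cycle as open.

**Parity-constrained matchings and cycles.**

- Algebraic methods [19, 10] give randomized algorithms whose running time is polynomial in the magnitude of the weights.
- Schlotter and Sebő [21] conjectured that a shortest odd cycle under conservative weights can be found in polynomial time. The conjecture is equivalent to the same statement for a minimum-weight odd $T$-join. Their algorithm is exponential in the number of components formed by the negative edges. They also proved that the shortest odd *path* problem is NP-hard.
- El Maalouly, Steiner and Wulf [8] showed how to find a perfect matching with a prescribed parity of red edges. They solved the version with an additional upper bound on the number of red edges (*Bounded Correct Parity Matching*) in bipartite graphs, and left general graphs open.
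- Recent deterministic algorithms for Exact Matching are restricted to bipartite graphs [4] or run in subexponential time [11].

### New results

We identify edge sets with their incidence vectors. All weights are rational and encoded in binary.

**Theorem 1.** Given a graph $G$ with edge weights $w$, one can compute in deterministic polynomial time a list of perfect matchings with the following property. Every perfect matching $N$ is an integer affine combination of listed matchings of weight at most $w(N)$.

**Theorem 2.** Let the edges also have labels in an abelian group $\Gamma$ in which label sums can be computed and compared in polynomial time. Let $\gamma\in\Gamma$. Then a minimum-weight perfect matching with label sum different from $\gamma$ can be found, or shown not to exist, in deterministic polynomial time.

Theorem 2 follows at once from Theorem 1. An integer affine combination of matchings with label $\gamma$ has label $\gamma$, so the list contains an optimal solution.

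**Theorem 3.** The nucleolus of a weighted $b$-matching game with $b\le 2$ can be computed in deterministic polynomial time, on any graph and whether or not the core is empty. The same holds for partitioned matching games [2] in which each player owns at most two vertices.

**Corollary 4.** Each of the following can be solved in deterministic polynomial time:

1. shortest odd cycle and Shortest Non-Zero Cycle under conservative weights;
2. minimum-weight odd $T$-join, with arbitrary weights;
3. Bounded Correct Parity Matching in general graphs;
4. the nucleon of $b$-matching games with $b\le2$.

Moreover, Exact Matching in general graphs is fixed-parameter tractable in the independence number.

The algorithm uses the ellipsoid method, and the exponent of its running time is an enormous constant. The results classify these problems but do not give practical algorithms.

### Outline of the proof

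The algorithm computes a polynomial-size family of cuts. It guesses how the desired matching crosses a bounded number of them, and solves an ordinary matching problem for each guess.

Suppose it misses a matching $M$ that is not generated by lighter ones. Then $M$ differs from the lightest perfect matching by one cycle $C$, and no computed cut separates long stretches of $C$ with few crossings. Path-matching duality therefore supplies many cheap connections between these stretches. We use them to write $M$ as an integer combination of lighter matchings, which is a contradiction.

The way we orient cuts is inspired by the tangles of Robertson and Seymour [20].

## 2. Tools

For a vertex set $S$, let $\delta(S)$ be its edge cut and $E[S]$ the set of edges inside it. In a graph with a perfect matching:

- an edge is *admissible* if some perfect matching contains it;
- an odd set $S$ is *tight* if every perfect matching has exactly one edge in $\delta(S)$.

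**(T1) Edmonds [7].** The perfect matching polytope is described by $x\ge0$, $x(\delta(v))=1$ for all $v$, and $x(\delta(S))\ge1$ for all odd $S$. In polynomial time one can find a minimum-weight perfect matching and an optimal dual solution whose odd sets form a laminar family.

**(T2) Cunningham and Geelen [3].** Let $T_1,T_2$ be disjoint vertex sets of size $r$. A *path-matching* consists of $r$ vertex-disjoint $T_1$–$T_2$ paths and a perfect matching of the remaining vertices. Path edges are counted once and matching edges twice. The convex hull of the path-matchings is described by $x\geq 0$ and

$$
\begin{aligned}
x(\delta(v))&=1 &&(v\in T_1\cup T_2),\\
x(\delta(v))&=2 &&(v\notin T_1\cup T_2),\\
x(\delta(S))&\ge2 &&(S\subseteq V\setminus(T_1\cup T_2),\ |S|\text{ odd}),\\
x(\delta(S))&\ge r &&(T_1\subseteq S\subseteq V\setminus T_2).
\end{aligned}
$$

The last family forces $x=0$ inside $T_1$ and inside $T_2$, so these sets need not be stable.

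The system can be separated using minimum cuts and minimum odd cuts. Hence, for a given objective, the ellipsoid method finds a *certificate* in polynomial time [12, §6.5]. A certificate is a polynomial-size subfamily of the sets in the last line such that dropping the rest of that line does not change the minimum. The minimum of an infeasible system is $+\infty$.

**(T3) Lovász [16].** A connected graph in which all edges are admissible has a tight cut decomposition. Each piece of it arises by contracting the parts of a partition of the vertex set into tight sets. A *Petersen piece* is one whose underlying simple graph is the Petersen graph.

Let $x$ be an integer vector in the linear span of the perfect matchings. Suppose that its restriction to each Petersen piece is an integer combination of perfect matchings of that piece. Then $x$ is an integer combination of perfect matchings.

**(T4) Pockets.** Let $H$ have a perfect matching. A *barrier* is a set $A$, possibly empty, such that $H-A$ has exactly $|A|$ odd components. Call an even component of $H-A$ a *pocket*. Counting the edges at $A$ gives three facts:

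- No perfect matching has an edge leaving a pocket.
- A matching that misses two vertices has at most two edges leaving a pocket.
- A pocket of a pocket is a pocket.

We also need the following fact.

> There is a non-empty vertex set $J$, connected by admissible edges, such that every component of $H-J$ is a pocket.

This follows from Lovász's Cathedral Theorem [17, §5.3]. Add edges to $H$ as long as this creates no new perfect matching, and let $J$ be the foundation of the resulting saturated graph. The remaining vertices form towers. Each tower is closed under perfect matchings and is attached only to a barrier contained in $J$. These barriers remain barriers when the added edges are removed.

## 3. The algorithm

We may assume that $G=(V,E)$ is simple, by subdividing edges twice. We may also assume that distinct perfect matchings have distinct weights: scale the weights to integers and replace the weight of the $i$-th edge by $2^{|E|+1}w_i+2^i$.

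Let $M_0$ be the lightest perfect matching. Fix an optimal dual solution $(y,z)$ with laminar family $\mathcal L$ and $z_B>0$ for $B\in\mathcal L$. Fix the constants

$$k=6\cdot10^{22},\qquad c_0=k\bigl(4500(k+1)+3\bigr),\qquad c=32c_0 .$$

**The procedure Guess($\mathcal B$).** Let $\mathcal B$ be a family of vertex sets. Consider every choice of at most $c$ sets $U_j\in\mathcal B$, including the empty choice, and every $X\subseteq\bigcup_j\delta(U_j)$ with $|X|\le 2kc$. Compute the lightest perfect matching $N$ with $N\cap\bigcup_j\delta(U_j)=X$. If it exists, record the pair $(R,N)$, where $R=\bigcup_jU_j$.

Let $G(R,N)$ be obtained from $G$ by deleting every edge outside $N\cup M_0$ that has an end in $R$.

**The algorithm.**

1. Let $\mathcal B_0$ consist of the members of $\mathcal L$, the singletons, and their complements.
2. For $i=0,1$, build $\mathcal B_{i+1}\supseteq\mathcal B_i$ as follows. Take every pair $(R,N)$ recorded by Guess($\mathcal B_i$) and every matching $F=F_1\mathbin{\dot\cup}F_2$ with $|F_1|=|F_2|=k$. Compute a certificate (T2) for minimizing $w$ in $G(R,N)-F$ with $T_j=V(F_j)$. Add its sets and their complements to $\mathcal B_{i+1}$.
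3. Output all matchings recorded by Guess($\mathcal B_2$).

Since $k$ and $c$ are constants, this takes polynomial time.

Call a perfect matching *essential* if it is not an integer affine combination of lighter perfect matchings. By induction on weight, Theorem 1 follows once we show that every essential matching is output.

**In Sections 4–7 we suppose that $M$ is essential and is not output.** Then $M\neq M_0$. Put $K=w(M)-w(M_0)>0$. Let $\Lambda$ be the lattice generated by the vectors $N-M_0$, where $N$ ranges over the perfect matchings lighter than $M$. We will prove that $M-M_0\in\Lambda$, which contradicts essentiality.

## 4. The structure of a missed matching

### 4.1 Small sets

An $M$-alternating cycle $D$ is *improving* if $w(M\triangle D)<w(M)$.

No two improving cycles $D_1,D_2$ are vertex-disjoint. Otherwise

$$M=(M\triangle D_1)+(M\triangle D_2)-(M\triangle D_1\triangle D_2),$$

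and $M$ would not be essential. Every cycle of $M\triangle M_0$ is improving, so $C=M\triangle M_0$ is a single cycle. Fix a forward direction on $C$.

A set $U\in\mathcal B_i$ is *$i$-small* if $|M\cap\delta(U)|\le2k$ and $U$ contains no improving cycle. We record three consequences.

- If $U\in\mathcal B_i$ and $|M\cap\delta(U)|\le 2k$, then $U$ or its complement is $i$-small.
- Singletons are $0$-small.
- An $i$-small set is $j$-small for $j\ge i$.

**Lemma 5.** Let $R$ be a union of at most $c$ $i$-small sets. Then Guess($\mathcal B_i$) records a pair $(R,N)$ with $G(R,N)=G(R,M)$. Moreover, some improving cycle avoids $R$, and $R$ does not contain $V(C)$.

*Proof.* Take the guess $X=M\cap\bigcup_j\delta(U_j)$, and let $N$ be its optimum. This $N$ is output, so $N\ne M$.

A cycle $D$ of $N\triangle M$ uses no edge of any $\delta(U_j)$. So $N\triangle D$ satisfies the same guess and is heavier than $N$. Hence $D$ is improving. It cannot lie inside any $U_j$, so it avoids $R$. Thus $N$ and $M$ agree on all edges meeting $R$.

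Finally, an improving cycle disjoint from $C$ would also improve $M_0$. So $D$ meets $C$. ∎

### 4.2 A cost function

Let $s^0\ge0$ be the vector of dual slacks. It vanishes on $M_0$, and $M_0$ has exactly one edge leaving each $B\in\mathcal L$. If a vector $x$ has degree $q$ at every vertex, then

$$w(x)-q\,w(M_0)=s^0(x)+\sum_{B\in\mathcal L}z_B\bigl(x(\delta(B))-q\bigr).\tag{1}$$

Call $B\in\mathcal L$ *heavy* if $|M\cap\delta(B)|>2k$. Let $\theta$ be the sum of $z_B$ over the heavy sets. By (1), $\theta\le K/(2k)$.

Replace each non-heavy set by a $0$-small side of its cut, keeping its dual value. Call the resulting family $\mathcal S$. It is cross-free, and by Lemma 5 no two of its members cover $V$. So $\mathcal S$ is laminar.

Set $s_e=0$ for $e\in M_0$. For $e\notin M_0$, let $s_e$ be $s^0_e$ plus the sum of $z_B$ over the heavy $B$ with $e\in\delta(B)$. For any matching $N$, perfect or not, define

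$$
\begin{aligned}
d_B(N)&=|B|-1-2|N\cap E[B]|,\\
n_B(N)&=|(N\setminus M_0)\cap\delta(B)|,\\
\ell(N)&=s(N)+\sum_{B\in\mathcal S}z_B\,d_B(N).
\end{aligned}
$$

The number $d_B(N)$ is even and non-negative. Moreover, $d_B(N)+1$ equals $|N\cap\delta(B)|$ plus the number of vertices of $B$ missed by $N$. In particular,

$$n_B(N)\le d_B(N)+1.\tag{2}$$

For a perfect matching $N$, equation (1) gives

$$w(N)-w(M_0)\le\ell(N)\le w(N)-w(M_0)+\theta.\tag{3}$$

A *strand* is an $M_0$-alternating path whose first and last edges lie in $M_0$. If $P$ is a strand or an $M_0$-alternating cycle, we write $\ell(P)$ for $\ell(M_0\triangle P)$, and likewise for $d_B$ and $n_B$.

An edge of $M\setminus M_0$ is *free* if it lies inside no member of $\mathcal S$. Let $N$ be a perfect matching. Suppose that deleting a set $F$ of free edges from $N\triangle M_0$ leaves components $P_j$. The functions $d_B$ and $\ell$ are affine and vanish at $M_0$, so for $B\in\mathcal S$,

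$$d_B(N)=\sum_jd_B(P_j),\qquad \ell(N)=s(F)+\sum_j\ell(P_j).\tag{4}$$

### 4.3 Cutting the cycle into blocks

An *atom* is a component of $C$ minus its free edges.

Every atom is covered by two $0$-small sets. To see this, partition $V$ into the maximal members of $\mathcal S$ and singletons. Each non-free edge of $M\setminus M_0$ lies inside a part, and exactly one edge of $M_0$ leaves each part. So an atom meets at most two parts.

An *arc* is a subpath of $C$ formed by consecutive atoms and the free edges between them. We use four kinds of arcs.

- An **$i$-step** is a shortest arc, starting at a given atom, that is contained in no $i$-small set. It is covered by three $i$-small sets.
- A **group** consists of $k+1$ consecutive $1$-steps. Its *terminals* are the $k$ free edges between these steps.
- A **joint** consists of $750$ consecutive groups.
- A **block** consists of $k$ repetitions of the pattern (joint, joint, $2$-step). Its *terminals* are the $k$ free edges that separate the two joints of a repetition.

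Cut $C$ greedily into blocks, and append any incomplete remainder to the last block. From now on, groups, joints and blocks refer to this fixed partition.

A complete or incomplete block is covered by $c_0$ $2$-small sets. So each final block is covered by $2c_0$ such sets. By Lemma 5 there are more than $16$ blocks.

The *cost* of an arc $O$ is $\ell(O)+s_f$, where $f$ is the free edge preceding $O$. By (3) and (4), costs are non-negative and additive, and the costs of the blocks sum to $\ell(M)\ge K$.

## 5. Cheap connections

Let $X$ and $Y$ be two distinct groups or two distinct blocks. Let $F_1,F_2$ be their sets of terminals, and put $F=F_1\cup F_2$ and $T_j=V(F_j)$.

- For groups, put $i=1$ and $R=\emptyset$.
- For blocks, put $i=2$, and let $R$ be a union of at most $c$ $1$-small sets covering all joints of $X$ and $Y$.

Let $G'=G(R,M)-F$. This graph contains $M_0$.

**Lemma 6.** The graph $G'$ has a $T_1$–$T_2$ path-matching. A lightest one, $\Pi$, satisfies $\ell(\Pi)\le K+2\theta$.

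Here $\Pi$ is a sum of two matchings. We define $\ell$, $d_B$ and $n_B$ on such a sum by adding their two values. The result does not depend on the splitting.

*Proof.* By Lemma 5, the algorithm computed a certificate for this instance, and the certificate's sets lie in $\mathcal B_i$. The vector $x^*=M+M_0-F$ satisfies the non-negativity, degree and odd-set constraints of (T2).

Suppose that $x^*(\delta(S))<2k$ for a set $S$ of the certificate. No edge of $F$ lies in $\delta(S)$. So both $M$ and $C$ have fewer than $2k$ edges in $\delta(S)$. Hence one side $U$ of the cut is $i$-small. By symmetry, assume that $T_1\subseteq U$ and $T_2\cap U=\emptyset$.

Deleting $F_1$ splits $C$ into $k$ paths with their ends in $U$. None of them lies inside $U$: one contains $T_2$, and each of the others contains an $i$-step. So $|C\cap\delta(S)|\ge2k$, a contradiction.

Thus $x^*$ satisfies the certificate's constraints. Hence $\Pi$ exists and $w(\Pi)\le w(x^*)$.

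Now apply (1) with $q=2$ to $x=\Pi+F$. The left side is at most $K$. For $B\in\mathcal S$ we have $x(\delta(B))-2=d_B(\Pi)$, because the edges of $F$ are free. For heavy $B$ we have $x(\delta(B))-2\ge n_B(\Pi)-2$. The bound follows. ∎

For disjoint vertex sets $I,J$ of equal size, an *$(I,J)$-linkage* is a spanning vertex-disjoint union of $|I|$ paths from $I$ to $J$, even cycles, and doubled edges. A linkage is also a sum of two matchings.

**Lemma 7.** For every partition $I_1,\dots,I_m$ of $T_1$, there are a partition $J_1,\dots,J_m$ of $T_2$ and $(I_h,J_h)$-linkages $\Pi_h$ in $G'$ such that

$$\sum_h(\Pi_h-2M_0)=\Pi-2M_0 .$$

*Proof.* As in [3], we use minors of the Tutte matrix $A$ of $G'$. This is the skew-symmetric matrix with one indeterminate $x_e$ for each edge. Put

$$\Delta(I,J)=\det A[V\setminus J,\;V\setminus I].$$

In the expansion of $\Delta(I,J)$, the terms containing an odd cycle cancel in pairs, by reversing that cycle. So the exponent vector of every monomial is an $(I,J)$-linkage. Each path-matching occurs with coefficient $\pm1$.

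Jacobi's identity gives $\Delta(I,J)=\pm\det A\cdot\det A^{-1}[I,J]$. The Laplace expansion of $\det A^{-1}[T_1,T_2]$ therefore yields

$$\Delta(T_1,T_2)\,(\det A)^{m-1}=\sum_{(J_1,\dots,J_m)}\pm\prod_h\Delta(I_h,J_h).$$

Grade the monomials by $w$. The unique lightest monomial of $\det A$ is $x^{2M_0}$. The monomial $x^\Pi$ is a lightest one in $\Delta(T_1,T_2)$, because an even cycle can be replaced by twice its lighter perfect matching.

So $x^{\Pi+2(m-1)M_0}$ has a non-zero coefficient on the left. It must then occur in one of the products on the right. ∎

We apply Lemma 7 in two ways, and fix the resulting linkages once and for all.

**Links between groups.** For each ordered pair of distinct groups $X,Y$, divide the terminals of $X$ into $k/3$ triples. Let $I_h$ be the set of six ends of the $h$-th triple. We call $\Pi_h$ a *link from $X$ to $Y$*.

Adding its three terminal edges to a link gives a spanning union of even cycles, doubled edges and three disjoint paths. Each of these paths meets $X$ and has both ends in $Y$.

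**Ears between blocks.** For each pair of distinct blocks, partition $T_1$ into singletons. A linkage between single vertices $u,v$ is the sum of a perfect matching and a matching $N$ that misses exactly $u$ and $v$. The set $N\triangle M_0$ contains a $u$–$v$ strand, which we call an *ear*.

In $G'$, the vertices of the joints of the two blocks meet only edges of $C$. So an ear begins by traversing the whole joint at $u$, and ends by traversing the whole joint at $v$. In particular, it leaves one block in a definite direction along $C$, and arrives in the other block in a definite direction. We write $+1$ for forward and $-1$ for backward.

Each terminal has one forward end and one backward end, and the $2k$ ears pair $T_1$ with $T_2$. So exactly $k$ ears leave in each direction, and exactly $k$ arrive in each direction. Hence the two direction-preserving types of ear are equally numerous, and so are the two direction-reversing types.

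Therefore each pair of blocks $a,b$ has a sign $\tau(a,b)=\tau(b,a)\in\{\pm1\}$ with the following property.

> For each $\varepsilon\in\{\pm1\}$, at least $k/2$ ears leave $a$ in direction $\varepsilon$ and arrive in $b$ in direction $\tau(a,b)\,\varepsilon$. (5)

Reversing the ears shows that (5) also holds with $a$ and $b$ exchanged.

**Light links and ears.** Let $M'$ be a perfect matching with $w(M')\le w(M)$. It will be chosen in Section 7. The signs $\tau$ do not depend on this choice.

Let $\mathcal V$ consist of the $B\in\mathcal S$ with $d_B(M)>0$ or $d_B(M')>0$. Put

$$\ell^+=\ell+\sum_{B\in\mathcal V}z_B\,n_B .$$

By (3), $\sum_{B\in\mathcal V}z_B\le K+\theta$. So (2) and Lemma 6 give

$$\ell^+(\Pi)\le2\ell(\Pi)+2(K+\theta)\le5K .$$

By Lemma 7, the non-negative numbers $\ell^+(\Pi_h)$ sum to $\ell^+(\Pi)$. The $\ell^+$-value of an ear is at most that of its linkage, since $\ell^+$ is non-negative and additive over the components of $N\triangle M_0$.

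Call a link or an ear *light* if its $\ell^+$-value is at most $15K/k$. By averaging, **every ordered pair of groups has a light link, and each type of ear in (5) includes a light ear.**

## 6. Closed walks that lie in the lattice

The *vector* of a closed $M_0$-alternating walk counts its edge traversals, with sign $-1$ on $M_0$ and $+1$ elsewhere. In general this vector need not be a combination of perfect matchings. We show that it is one when the walk consists of a few paths that overlap in joints.

Let $N^*\in\{M,M'\}$. Let $O$ be an arc of cost at least $K/100$ such that $O$ and its two flanking free edges lie in $N^*\triangle M_0$.

A *tour* for $(N^*,O)$ is a collection of closed $M_0$-alternating walks, made of at most $24$ *pieces* in total, that satisfies the following conditions.

- Along each walk the pieces alternate between two kinds. One kind is a light ear. The other is a strand of $N^*\triangle M_0$ that is disjoint from $O$ and is flanked in $N^*\triangle M_0$ by free edges.
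- Each piece starts with a joint and ends with a different joint.
- Consecutive pieces overlap in a joint: the last joint of one is the first joint of the next, traversed in the same direction.

Pieces may otherwise intersect arbitrarily.

**Lemma 8.** The vector $\zeta$ of a tour lies in $\Lambda$.

*Proof.* In this proof, "joint" means one of the at most $24$ overlap joints, and "group" means a group in such a joint. Choose a light link for every ordered pair of groups, and split each link into two matchings.

Let $N_1,\dots,N_t$ be these matchings, together with $M_0\triangle P$ for each ear $P$ of the tour. Then $t<10^9$, and $\ell^+(N_j)\le15K/k$ for every $j$.

Let $Q$ be the matching such that $Q\triangle M_0$ is obtained from $N^*\triangle M_0$ by deleting $O$ and its flanking edges. By (3) and (4),

$$\ell(Q)\le 0.99K+\theta,\qquad d_B(Q)\le d_B(N^*)\quad(B\in\mathcal S).\tag{6}$$

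Also by (4), $d_B(P)\le d_B(Q)$ whenever $P$ is a piece that is not an ear, or an arc inside a joint.

**Step 1: an auxiliary graph.** Call $B\in\mathcal S$ *intact* if $d_B$ vanishes on $Q$ and on every $N_j$. Then $d_B$ also vanishes on every piece.

Consider a visit of the tour to an intact set $B$. Joints contain many free edges, and free edges do not lie inside $B$. So the visit, with its entering and leaving edges, lies within one piece. Since $d_B$ vanishes on that piece, exactly one of these two edges belongs to $M_0$.

Form a multigraph $H$ by contracting the maximal intact sets. Among the edges not inside a contracted set, keep:

- one copy of each edge of $M_0$;
- one copy for each traversal of a non-$M_0$ edge by the tour;
- one copy for each non-$M_0$ edge of each link matching.

Each copy $e$ comes from a matching $N_e$ that contains it. In the three cases, $N_e$ is respectively $M_0$, the matching $M_0\triangle P$ for a piece $P$ containing that traversal, or the link matching.

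Define the *lift* of $e$ to be $e$ together with $N_e\cap E[B]$ for each contracted set $B$ at an end of $e$. Since $d_B(N_e)=0$, these additional edges cover all of $B$ except the end of $e$. Therefore perfect matchings of $H$ lift to perfect matchings of $G$.

Let $\bar M_0$ and $\bar\zeta$ be the images of $M_0$ and $\zeta$ in $H$. Extend lifting linearly. By our description of visits, $\bar M_0$ lifts to $M_0$ and $\bar\zeta$ lifts to $\zeta$. Pieces, and arcs inside joints, become strands of $H$.

**Step 2: every lifted perfect matching $N$ is lighter than $M$.** Each edge of $N\setminus M_0$ belongs to $Q$ or to some $N_j$. So

$$s(N)\le s(Q)+\sum_js(N_j).$$

If $B$ is intact, then $d_B(N)=0$. Indeed, inside the contracted set containing $B$, the matching $N$ agrees with some $N_e$.

If $B$ is not intact, put $m_B=\sum_jn_B(N_j)$. By (2),

$$d_B(N)\le n_B(N)\le d_B(Q)+1+m_B .$$

Both $d_B(N)$ and $d_B(Q)$ are even, so $d_B(N)\le d_B(Q)+2m_B$. We bound the extra term in two cases.

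- If $d_B(Q)>0$, then $B\in\mathcal V$ by (6). So $z_Bm_B$ is counted in $\sum_j\ell^+(N_j)$.
- If $d_B(Q)=0$, then $\sum_jd_B(N_j)\ge1$. So (2) gives $m_B\le(t+1)\sum_jd_B(N_j)$.

Summing these bounds and using (3) and (6), we obtain

$$
w(N)-w(M_0)\le\ell(Q)+2(t+1)\sum_j\ell^+(N_j)
\le0.99K+\frac K{2k}+\frac{30\,t(t+1)K}k<K .
$$

It now suffices to show that $\bar\zeta$ is an integer combination of differences of perfect matchings of $H$.

**Step 3: a pocket cannot separate two groups.** Let $g\in\bar M_0$ and $H'=H-V(g)$. We claim that a pocket $Z$ of $H'$ that contains a group $Y$ meets every other group $X$.

Suppose that $Z$ misses $X$. Let $A$ be a barrier of $H'$ that defines $Z$. Consider the chosen link from $X$ to $Y$ together with its three terminal edges, counted with multiplicity. Its degree at each vertex of $H$ is at most two, because contracted sets are intact. We count its edges into $A\cup V(g)$.

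- Its three paths start and end in $Z$ and visit $X$. So at least six of its edges leave $Z$.
- An odd component of $H'-A$ corresponds to an odd vertex set of $G$ that contains no end of these paths. Such a set is not a union of even cycles and doubled edges. So at least two edges leave it.

All these edges end in $A\cup V(g)$. Hence $6+2|A|\le2(|A|+2)$, a contradiction.

**Step 4: a tight cut cannot separate two runs.** A *run* consists of three consecutive groups of a joint. Suppose that a tight set $S$ of $H$ contains one run and is disjoint from another.

Let $g$ be the edge of $\bar M_0$ in $\delta(S)$, and put $H'=H-V(g)$. Both runs are strands that do not use $g$, so they lie in $H'$. Since $S$ is tight, no edge of $\delta(S)$ is admissible in $H'$.

Choose an inclusion-minimal pocket $Z$ of $H'$ that contains a group. One exists, because the components of $H'$ are pockets.

By Step 3, $Z$ meets all three groups of each run. By (T4), a strand crosses $\delta(Z)$ at most twice. So $Z$ contains a whole group from each of the two runs.

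Apply (T4) to $H'[Z]$ to get a set $J$. Every component of $H'[Z]-J$ is a smaller pocket of $H'$, so it contains no group. Hence $J$ meets both runs.

But $J$ is connected by edges that are admissible in $H'$. One of these edges must lie in $\delta(S)$, a contradiction.

**Step 5: $\bar\zeta$ lies in the linear span.** Let $S$ be a tight set of $H$. By Step 4, one side of its cut meets every joint. Cut the tour at one vertex of each joint on that side.

This splits the tour into alternating paths, each with both ends on the same side. Such a path crosses $\delta(S)$ an even number of times, and at most once by an edge of $\bar M_0$. So it contributes a non-negative amount to $\bar\zeta(\delta(S))$. Thus $\bar\zeta(\delta(S))\ge0$.

Also, $\bar\zeta$ has degree zero at every vertex, and it is non-negative on inadmissible edges.

Let $x^\circ$ be a relative interior point of the perfect matching polytope of $H$. The only inequalities of (T1) that hold with equality at $x^\circ$ are those of inadmissible edges and tight sets. So $x^\circ+\eta\bar\zeta$ lies in the polytope for small $\eta>0$. It follows that:

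- $\bar\zeta$ is a real combination of differences of perfect matchings;
- every edge of the tour is admissible in $H$;
- $\bar\zeta(\delta(S))=0$ for every tight set $S$.

**Step 6: integrality.** Delete the inadmissible edges of $H$, and consider one component together with the walks of the tour that lie in it. By (T3), it suffices to check each Petersen piece of this component. Let $S_1,\dots,S_{10}$ be the tight sets that define such a piece.

The tour uses the $\bar M_0$-edge of $\delta(S_i)$ at most $24$ times. Since $\bar\zeta(\delta(S_i))=0$, it crosses $\delta(S_i)$ at most $48$ times. So it moves between different parts at most $240$ times in total.

Each joint contains $250$ disjoint runs, so one of its runs lies inside a single part. By Step 4, this part is the same for all joints in the component. Call it $S_1$.

Cut the walks at one vertex of $S_1$ in each joint. As in Step 5, each resulting path contributes non-negatively to each $\bar\zeta(\delta(S_i))$. These totals are zero, so every contribution is zero.

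Thus each path either avoids $\delta(S_i)$, or crosses it by exactly one $\bar M_0$-edge and one other edge. Its restriction to the Petersen piece is therefore a difference of two perfect matchings of that piece. This verifies the hypothesis of (T3).

Hence, on each component, $\bar\zeta$ is an integer combination of perfect matchings. The coefficients sum to zero, because the degrees of $\bar\zeta$ are zero. Extend these matchings by $\bar M_0$ on the other components and lift them. By Step 2, $\zeta\in\Lambda$. ∎

## 7. Proof of Theorem 1

We will choose three consecutive *reference blocks* $r_1,r_2,r_3$. For every other block $a$, pick $i<j$ and a sign $\sigma$ with

$$\tau(a,r_i)=\tau(a,r_j)=\sigma .$$

Call $(i,j,\sigma)$ the *colour* of $a$. There are six colours.

For a given colour, name the blocks $r_i,r_j$ as $r,r'$, so that moving in direction $\sigma$ within the reference blocks leads from $r$ to $r'$. Once $M'$ has been chosen, use (5) to fix two light ears for each block $a$ of that colour:

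- its *out-ear* leaves $a$ forwards and arrives in $r$ in direction $\sigma$;
- its *in-ear* leaves $r'$ in direction $\sigma$ and arrives in $a$ forwards.

For distinct blocks $a,b$ of the same colour, let $W(a,b)$ be the closed walk with the following four pieces:

1. the in-ear of $a$;
2. the forward arc $P(a,b)$ of $C$, from the arrival joint in $a$ to the departure joint in $b$;
3. the out-ear of $b$;
4. the arc within the reference blocks from the arrival joint in $r$ to the departure joint in $r'$.

Let $\zeta(a,b)$ be its vector.

### Case 1: every block costs less than $K/100$

Put $M'=M$, and choose any three consecutive reference blocks. Moving forward from them, do the following seven times. Take a *batch* of seven consecutive blocks. Then take a *gap*, meaning a shortest sequence of blocks of total cost at least $K/100$.

Together with the reference blocks, this uses cost less than $(3+7\cdot9)K/100<K$. So the construction does not wrap around $C$.

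Each batch contains two blocks of the same colour. Among the seven batches, two do so for the same colour. We obtain blocks $a,a'$ in one batch and $b,b'$ in a later batch, in this order and all of one colour.

The arcs used by $W(a,b')$, $W(a,a')$ and $W(b,b')$ avoid the gap after the later batch. The arcs used by $W(b,a')$ avoid the gap after the earlier batch. So each of the four walks is a tour with $N^*=M$, and Lemma 8 puts its vector in $\Lambda$. Now

$$\zeta(a,b')+\zeta(b,a')-\zeta(a,a')-\zeta(b,b')=M-M_0 .$$

Indeed, the ears cancel. The arcs of the fourth kind also cancel, as one sees by splitting them at a common vertex. The four forward arcs, taken with these signs, cover $C$ exactly once.

So $M-M_0\in\Lambda$.

### Case 2: some block $O$ costs at least $K/100$

Let the three blocks after $O$ be the reference blocks. Partition the remaining sequence of blocks into intervals as follows. Start at the first unused block and end at the last block of the same colour. Each interval exhausts a colour, so there are at most six intervals.

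*Mark* $O$, the reference blocks, and the end blocks of all intervals. At most $16$ blocks are marked. By Lemma 5, some improving cycle $D$ avoids all marked blocks. Put $M'=M\triangle D$, and now choose the light ears.

Take the walk $W(a,b)$ for every interval with distinct end blocks $a,b$. These walks form a tour for $(M,O)$. By Lemma 8, its vector $\zeta$ lies in $\Lambda$.

Let $N$ be the symmetric difference of $M_0$ with all the arcs $P(a,b)$ of these intervals. The matching $N$ agrees with $M$ at every vertex outside the marked blocks. So $D$ is $N$-alternating, and $N'=N\triangle D$ is a matching that misses the same vertices as $N$.

The set $N'\triangle M_0$ is obtained from $M'\triangle M_0$ by deleting the parts of $C$ outside the arcs $P(a,b)$. Its components are of two kinds.

- **Strands.** They avoid $O$ and are flanked in $M'\triangle M_0$ by free edges. Since $D$ avoids the marked blocks, they begin and end with the same joints as the arcs $P(a,b)$, though the ends may be paired differently.
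- **Cycles.** Each cycle $Z$ is a component of $M'\triangle M_0$. So $w(M_0\triangle Z)\le w(M')<w(M)$, and the vector of $Z$ lies in $\Lambda$.

In the tour, replace the arcs $P(a,b)$ by these strands. The result is a tour for $(M',O)$ with the same number of pieces. By Lemma 8, its vector $\zeta'$ lies in $\Lambda$.

The vector $M'-M=N'-N$ equals $\zeta'-\zeta$ plus the vectors of the cycles $Z$. Hence $M'-M\in\Lambda$. Also $M'-M_0\in\Lambda$, since $M'$ is lighter than $M$. So $M-M_0\in\Lambda$.

Both cases contradict the essentiality of $M$. Hence every essential matching is output. This proves Theorem 1, and with it Theorem 2. ∎

## 8. Applications

### Proof of Theorem 3

We follow the scheme of Maschler, Peleg and Shapley [18]. Handling its subspace condition through non-zero constraints is an idea from [15] and [6]. We include the details for completeness.

Let $V$ be the set of $n$ players.

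**An oracle.** Given $x\in\mathbb Q^V$ and $a\in\mathbb Z^V$, we minimize $x(S)-\nu(S)$ subject to $a(S)\ne0$. Build the following graph, in which unspecified weights and labels are zero.

- For each player $v$, create vertices $v_1,v_2$. Join them by an edge of weight $-x_v$ and label $a_v$.
- For each edge $e=uv$ of the game, create adjacent vertices $e_u,e_v$. Join $e_u$ to $u_i$ for $i\le b_u$, and $e_v$ to $v_i$ for $i\le b_v$. Give these joining edges weight $-w_e/2$.
- Add a clique of $2n$ dummy vertices, each adjacent to every $v_i$.

A perfect matching determines the coalition $S$ of players whose edge $v_1v_2$ is unused. It also determines a $b$-matching $Y$ inside $S$, consisting of the edges $e$ for which $e_ue_v$ is unused.

Every such pair $(S,Y)$ arises in this way, because the number of copies $v_i$ left for the dummy vertices is even. The perfect matching has weight $x(S)-w(Y)-x(V)$ and label $a(V)-a(S)$. So Theorem 2 with $\gamma=a(V)$ solves the problem.

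For partitioned matching games, let $v_1,v_2$ be the vertices owned by player $v$, adding an isolated vertex if necessary. Attach each edge gadget to the ends of its edge. The rest is unchanged.

Running the oracle over an integer basis of $L^\perp$ minimizes the excess over all coalitions whose incidence vector lies outside a given rational subspace $L$.

**The nucleolus.** We maintain equations $x(S_j)-\nu(S_j)=\varepsilon_j$ that the nucleolus satisfies. We start with $S_0=V$ and $\varepsilon_0=0$. Let $L$ be the span of the $S_j$.

While $L\ne\mathbb Q^V$, maximize $\varepsilon$ subject to these equations and

$$x_v\ge\nu(\{v\})\quad(v\in V),\qquad x(S)-\nu(S)\ge\varepsilon\quad(S\notin L).$$

The oracle separates this program. Coalitions in $L$ have constant excess on its feasible region. So the nucleolus is an optimal solution.

An optimal dual solution, computable as in [12], identifies a coalition $S\notin L$ whose constraint is tight in every optimum. Add its equation. After $n-1$ rounds, the equations determine the nucleolus.

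All constraint matrices have entries $0,\pm1$. By Cramer's rule, the common denominator of the data and the $\varepsilon_j$ grows by a factor of at most $(n+1)!$ in each round. Each $\varepsilon_j$ is an excess of an imputation, so its magnitude is at most $\nu(V)$. Hence all numbers have polynomial size. ∎

### Proof of Corollary 4

For item 1, use the gadget above with $b=2$, $x=0$, $a=0$ and no dummy vertices. Give each joining edge of $e=uv$ weight $w_e/2$, and put the label of $e$ on the two joining edges at $e_u$.

Perfect matchings now correspond to unions of vertex-disjoint cycles, with the same weight and label. A lightest union with non-zero label contains a cycle with non-zero label. By conservativeness, that cycle is no heavier than the union, so it is optimal.

Taking $\Gamma=\mathbb Z$ gives Shortest Non-Zero Cycle. Taking $\Gamma=\mathbb Z_2$ with all labels equal to $1$ gives shortest odd cycle.

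Item 2 is polynomially equivalent to shortest odd cycle under conservative weights [21].

For item 3, give red edges weight $1$ and label $1\in\mathbb Z_2$, give the other edges weight and label $0$, and forbid the wrong parity in Theorem 2.

Item 4 follows from item 1 and the reduction in [1]. The last assertion follows from item 3 and the reduction in [8]. ∎
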